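# TORIC DEGENERATIONS OF ARBITRARY PROJECTIVE VARIETIES

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** *In each dimension $n\ge4$ we construct a normal complex projective variety, singular at one point, which lies in no flat projective family with a toric fibre. The base may be any irreducible variety, the polarization is arbitrary, and the family need not be isotrivial. We show that no such variety exists in positive characteristic. We also show that, in any characteristic, every projective variety degenerates to a toric variety over the affine line after finitely many smooth points have been blown up.*

## 0. Introduction.

**0.1.** Let $k$ be an algebraically closed field. Varieties are reduced and irreducible. A variety is *toric* if a torus acts on it with a dense orbit; normality is not required.

Caldero [6] degenerated Schubert varieties to toric varieties by filtering their coordinate rings so that the graded ring is a semigroup algebra. The method was extended to spherical varieties in [1] and turned into a general mechanism by Anderson [2]. It raises the following questions for an arbitrary projective variety $X$.

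**Degeneration Problem.** *(a) Is there a flat projective family over $\mathbb A^1$ whose fibre over $0$ is toric and whose other fibres are isomorphic to $X$?*

*(b) Is there at least a flat projective family, over some irreducible variety, in which one fibre is $X$ and another is toric?*

The existence of toric degenerations is singled out as a basic question in [12] and [16]. Kaveh, Manon and Murata [12] showed that one can always reach a variety with a torus action of complexity one. They also showed that a line bundle on a smooth curve has a $\mathbb G_m$-equivariant toric degeneration only if it is proportional to the class of a point. Other negative results concern rational plane curves [11] and general hypersurfaces in their given embedding [10].

These obstructions all keep the line bundle fixed and use isotrivial families. They say nothing about (b), where both $X$ and its polarization may first be deformed. Indeed, every smooth curve satisfies (a) for a suitable polarization, and a general hypersurface satisfies (b).

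**0.2.** Our main result is that even (b) fails over $\mathbb C$.

**Theorem 1.** *Let $n\ge4$, and let $C$ be a smooth complex projective curve of genus at least $2$ defined over $\overline{\mathbb Q}$. There is a normal projective variety $X$ of dimension $n$, with a single singular point, which has the following property. In every flat projective family over an irreducible variety having $X$ as a fibre, every reduced and irreducible fibre admits a dominant rational map to $C$. In particular, no fibre is toric.*

Thus, in no projective embedding does $X$ share a component of the Hilbert scheme with a toric variety. Two existence theorems complete the picture.

**Theorem 2.** *If $k$ has positive characteristic, every projective variety satisfies (b).*

**Theorem 3.** *Let $X$ be a projective variety of dimension $n$ over any algebraically closed field. The blow-up of $X$ at a suitable finite set of smooth points satisfies (a). The normalization of the toric fibre is $\mathbb P^n$.*

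We do not settle (b) for smooth complex varieties; Remark 4.2 explains why our example has to be singular.

The proof of Theorem 1 uses a rational map $\varphi:X\dashrightarrow C$. It sends the zero-cycle $L^n$ of an ample line bundle $L$ to a divisor class on $C$. Along a family with a toric fibre, this class must tend to a multiple of a point. This is a higher-dimensional form of the condition found for curves in [12]. The difficulty is to prevent the class from moving when $X$ is deformed, and to do so for all $L$ at once.

We start from a cone, which has no nontrivial line bundle algebraically equivalent to zero. We then blow up points and curves that record a Belyi map on $C$. This freezes both $C$ and the line bundle defining the cone. The Mordell–Lang theorem allows us to treat all polarizations together. The use of blow-ups to impose conditions on deformations follows Vakil [18], and the treatment of cones goes back to Schlessinger [17] and Fujita [9].

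Theorems 2 and 3 are more elementary. They rest on a form of the simplex criterion of Anderson, Küronya and Lozovanu [3].

## 1. Notations and recollections.

**1.1.** Let $L$ be an ample line bundle on a projective variety $X$ of dimension $n$, and set $R=\bigoplus_m H^0(X,L^m)$. Fix a smooth point $p$, a trivialization of $L$ near $p$, and local parameters $x_1,\dots,x_n$. For a nonzero section $s$, let $\nu(s)\in\mathbb N^n$ be the lexicographically smallest exponent in its Taylor expansion. Set
$$\Gamma=\{(m,\nu(s)),\ 0\ne s\in R_m\}.$$
Let $\Delta(L)$ be the closed convex hull of the points $\nu(s)/m$, $m>0$. The following is [14, Theorem 2.3] and [2].

**Theorem.** *(i) The volume of $\Delta(L)$ is $L^n/n!$.*

*(ii) If $\Gamma$ is finitely generated, there is a finitely generated flat graded $k[t]$-algebra $\mathcal R$ with $\mathcal R/t\mathcal R\simeq k[\Gamma]$ and $\mathcal R[t^{-1}]\simeq R[t,t^{-1}]$. In particular, $X$ satisfies (a).* ◇

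**1.2.** We need the following part of Benoist's Bertini theorem [5].

**Theorem.** *Let $Z\subset\mathbb P^N$ be a closed subvariety of dimension at least $2$, and let $e\ge2$. The forms of degree $e$ whose zero set in $Z$ is not irreducible of dimension $\dim Z-1$ form a subset of codimension at least $e-1$.* ◇

**1.3.** In the rest of this section, $k=\mathbb C$ and $C$ is as in Theorem 1, of genus $g$. Call an element of $\operatorname{Pic}(C)\otimes\mathbb Q$ *pointed* if it is the class of a point of $C$.

The Mordell–Lang theorem [7], [15] says that $C$ meets a subgroup of finite rank of its Jacobian in a finite set. Hence:

**Theorem.** *A finite dimensional subspace of $\operatorname{Pic}(C)\otimes\mathbb Q$ contains the classes of only finitely many points of $C$.* ◇

**Corollary.** *There is a morphism $\beta:C\to\mathbb P^1$, of some degree $d$ and unramified outside $\{0,1,\infty\}$, such that $A/d$ is not pointed, where $A=\beta^*\mathcal O(1)$.*

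*Proof.* By the theorem, there are $P,Q\in C(\overline{\mathbb Q})$ with different classes in $\operatorname{Pic}(C)\otimes\mathbb Q$. Again by the theorem, there are positive integers $a,b$ such that $(aP+bQ)/(a+b)$ is not pointed. A multiple of $aP+bQ$ is the class of $f^*\mathcal O(1)$ for a finite morphism $f:C\to\mathbb P^1$ defined over $\overline{\mathbb Q}$.

By Belyi's theorem [4], there is a finite morphism $h:\mathbb P^1\to\mathbb P^1$, unramified outside $\{0,1,\infty\}$, which maps the critical values of $f$ into $\{0,1,\infty\}$. Take $\beta=h\circ f$. ◇

We fix such a $\beta$. The points of $\beta^{-1}\{0,1,\infty\}$ are called *cusps*, and $e_c$ denotes the ramification index at a cusp $c$. By the Riemann–Hurwitz formula, $d-(2g-2)$ is the number of cusps. Hence $H^1(C,A)=0$.

**1.4.** Let $D$ be a disc centred at $0$. A *deformation* of a projective variety $X$ is a proper flat holomorphic map $\mathcal X\to D$ with central fibre $X$. We shrink $D$ whenever necessary.

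**Theorem.** *Let $\mathcal X$ be a deformation of a normal projective variety $X$.*

*(i) Let $V$ be a compact submanifold of the smooth locus of $X$, with normal bundle $N$. If $H^1(V,N)=0$, then $V$ extends to a submanifold of $\mathcal X$ which is smooth and proper over $D$.*

*(ii) Suppose that $X$ is the blow-up of $X'$ along a smooth subvariety $Z$ of codimension at least $2$, contained in the smooth locus of $X'$. Then $\mathcal X$ is the blow-up of a deformation of $X'$ along a smooth deformation of $Z$.* ◇

Part (i) is Kodaira's stability theorem [13]. For (ii), the exceptional divisor and its projective bundle structure extend by [13], and the extended divisor is blown down by [8]. Both arguments take place near the submanifold in question, so singularities elsewhere play no role.

**1.5.** Let $Z$ be a projective variety of dimension $n$, with a line bundle $L$ and a rational map $\psi:Z\dashrightarrow C$. Intersect the closure of the graph of $\psi$ with $c_1(L)^n$ and push the result forward to $C$. This defines a class
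$$m(\psi,L)\in\operatorname{Pic}(C)$$
of degree $L^n$. If $\psi$ is constant with value $p$, this class is $(L^n)\,p$.

**Lemma.** *Let $\mathcal Z\to S$ be a flat projective family of varieties over a smooth base, and let $\mathcal L$ be relatively ample. Let $\Psi$ be a morphism to $C$, defined on an open set $\Omega\subset\mathcal Z$ which meets the fibre over $s_0$. Assume that each $\Psi_s$ is a rational map. Then, near $s_0$, a fixed positive multiple of $m(\Psi_s,\mathcal L_s)$ is a morphism from $S$ to $\operatorname{Pic}(C)$. This holds in both the algebraic and the analytic category.*

*Proof.* For large $j$, the bundle $\mathcal L^j$ is very ample on $Z_{s_0}$ and its sections extend over a neighbourhood of $s_0$. Choose $n$ general sections. On $Z_{s_0}$ they cut out a reduced finite set of smooth points lying in $\Omega$. Near $s_0$, their zero scheme is therefore finite étale over $S$ and contained in $\Omega$. Its image under $\Psi$ is a family of effective divisors on $C$ representing $j^n\,m(\Psi_s,\mathcal L_s)$. ◇

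## 2. Existence of toric degenerations.

**2.1.** The following criterion is a variant of the one in [3].

**Proposition.** *Let $L$ be an ample line bundle on a projective variety $X$ of dimension $n$. Let $s_i\in H^0(X,L^{m_i})$, $1\le i\le n$, be sections whose only common zero is a smooth point $p$. Suppose that the differentials of $s_1,\dots,s_{n-1}$ at $p$ are independent. Then the semigroup $\Gamma$ of 1.1 is finitely generated for a suitable choice of local parameters.*

*Proof.* Take $x_i=s_i$ for $i<n$, and complete these to a system of local parameters. Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\mathbb Z^n$. Then $\nu(s_i)=\mathbf e_i$ for $i<n$, and $\nu(s_n)=\delta\mathbf e_n$, where
$$\delta=\dim_k\mathcal O_{X,p}/(s_1,\dots,s_n)=m_1\cdots m_n\,L^n .$$
Choose a section $s_0$ of a positive power of $L$ which does not vanish at $p$. Then $\nu(s_0)=0$.

So $\Delta(L)$ contains the simplex with vertices $0$, $\mathbf e_i/m_i$ for $i<n$, and $\delta\mathbf e_n/m_n$. This simplex has volume $L^n/n!$. By Theorem 1.1 (i), it equals $\Delta(L)$.

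Let $\Gamma_0\subset\Gamma$ be generated by the elements coming from $s_0,\dots,s_n$. We have shown that $\Gamma$ lies in the cone spanned by $\Gamma_0$. The lattice points of this cone span a finite $k[\Gamma_0]$-module, and $k[\Gamma]$ is a submodule of it. Hence $k[\Gamma]$ is finitely generated. ◇

**2.2.** *Proof of Theorem 3.* If $n=1$, apply Proposition 2.1 to $L=\mathcal O(p)$ for a smooth point $p$. Suppose that $n\ge2$. Embed $X$ in a projective space and fix $e>n$.

Apply Theorem 1.2 to the successive intersections. It shows that the $(n-1)$-tuples of forms of degree $e$ whose zero set in $X$ is not an irreducible curve have codimension at least $e-1$. The hyperplanes of an $n$-dimensional vector space depend on $n-1$ parameters, and $n-1<e-1$. So general forms $s_1,\dots,s_n$ of degree $e$ have the following property:

$(*)$ every hyperplane in the span of the $s_i$ cuts out an irreducible curve in $X$.

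By Bertini's theorem, we may also assume that the $s_i$ meet transversally in $X$, at smooth points $p,q_1,\dots,q_l$. Let $X'$ be the blow-up of $X$ at $q_1,\dots,q_l$, with exceptional divisors $E_j$. Set
$$L=\mathcal O(e)\otimes\mathcal O(-E_1-\dots-E_l).$$
The $s_i$ define sections of $L$ whose only common zero is $p$. They give a morphism $\theta:X'\setminus\{p\}\to\mathbb P^{n-1}$, which is an isomorphism on each $E_j$.

We claim that $L$ is ample. By the Nakai–Moishezon criterion and induction on dimension, it suffices to find, on each subvariety $Z$ of positive dimension, a nonzero section of $L$ which vanishes somewhere.

If $p\in Z$, one of the $s_i$ will do. If $p\notin Z$, it suffices to show that $\theta$ is not constant on $Z$. Suppose that it is constant. Then $Z$ is not contained in any $E_j$, so $Z$ is the strict transform of one of the curves in $(*)$. But all these curves pass through $p$. This proves the claim.

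Proposition 2.1 and Theorem 1.1 (ii) now show that $X'$ satisfies (a).

In both cases all $m_i$ and $\delta$ equal $1$, so $\Delta(L)$ is the standard simplex. The semigroup $\Gamma$ contains every $(1,\mathbf e_i)$, and $(m,0)$ for all large $m$. It therefore generates $\mathbb Z^{n+1}$, and the normalization of $\operatorname{Proj}k[\Gamma]$ is $\mathbb P^n$. ◇

**2.3.** *Proof of Theorem 2.* Let $\mathbb F\subset k$ be the algebraic closure of the prime field. Fix an ample line bundle $L$ on $X$. By spreading out, there are an $\mathbb F$-variety $T$ and a flat projective family over $T$ with geometrically integral fibres and a relatively ample line bundle, such that $(X,L)$ is the fibre over a $k$-point of $T$. Let $(X_1,L_1)$ be the fibre over an $\mathbb F$-point.

General sections $s_1,\dots,s_{n-1}$ of a very ample power of $L_1$ cut out an irreducible curve $Z$, which we give its reduced structure. Choose $p\in Z$ at which $X_1$ is smooth and the differentials of these sections are independent.

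The group $\operatorname{Pic}^0(Z)$ is the group of $\mathbb F$-points of an algebraic group, so it is torsion. Hence a power of $L_1|_Z$ has a section vanishing only at $p$. By Serre vanishing, a power of this section lifts to a section $s_n$ on $X_1$. Thus Proposition 2.1 applies to $(X_1,L_1)$. Let $\mathcal R$ be the algebra given by Theorem 1.1 (ii), and let $X_0$ be the toric fibre.

Choose $m$ such that the Veronese subalgebra $\mathcal R^{(m)}$ is generated in degree one, and such that the $m$-th power of the polarization is very ample without higher cohomology on all fibres over $T$. These fibres, embedded by all bases of their spaces of sections, form an irreducible subset of a Hilbert scheme over $\mathbb F$. Let $\mathcal H$ be its closure.

The family $\operatorname{Proj}\mathcal R^{(m)}$ exhibits $X_0$ as a flat limit of such embeddings of $X_1$. So $X_0\in\mathcal H$. The variety $\mathcal H_k$ is irreducible, and its universal family has both $X$ and $(X_0)_k$ as fibres. ◇

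## 3. A cone with marked curves.

From now on $k=\mathbb C$ and $n\ge4$.

**3.1.** Let $Y$ be the blow-up of $\mathbb P^{n-2}$ at $n$ points in general position. These points form a projective frame, so
$$H^0(Y,T_Y)=H^1(Y,T_Y)=H^1(Y,\mathcal O_Y)=0.\tag{3.1.1}$$
Fix an ample line bundle $B_0$ on $Y$ and set $B=B_0^r$. Since $\dim Y\ge2$, for large $r$ we have
$$H^1(Y,B)=0,\qquad H^i(Y,B^{-j})=H^i(Y,T_Y\otimes B^{-j})=0\quad(i=0,1,\ j\ge1).\tag{3.1.2}$$
A further lower bound on $r$ will be imposed in 3.2.

Set $V=C\times Y$ and $M=A\boxtimes B$. Let
$$K=\operatorname{Proj}\Big(\bigoplus_{j\ge0}H^0(V,M^j)\,[x]\Big),\qquad \deg x=1,$$
be the projective cone. It is normal of dimension $n$, and its only singular point is the vertex $o$. The complement of $o$ is the total space $\operatorname{Tot}(M)$. The zero section $V$ is an ample Cartier divisor on $K$, whose class we denote by $H$.

The cone has a resolution $K^\sharp$, the $\mathbb P^1$-bundle over $V$ which compactifies $\operatorname{Tot}(M)$. Its section at infinity is contracted to $o$. A line bundle on $K^\sharp$ which is trivial on that section is a multiple of $H$. Hence $\operatorname{Pic}K=\mathbb ZH$.

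Fix $y\in Y$ and a trivialization of $B_0$ near $y$. The part of $\operatorname{Tot}(M)$ lying over $C\times\{y\}$ is the surface $\Sigma=\operatorname{Tot}(A)$. Write $\beta=a/b$, where $a,b\in H^0(C,A)$ have no common zero. Let $\sigma_1,\sigma_2,\sigma_3\subset\Sigma$ be the graphs of $0$, $a$ and $b$.

The differences of these three sections are $a$, $b$ and $a-b$, up to sign. So the graphs meet only over the cusps. Over a cusp $c$, exactly two of them meet, with contact of order $e_c$.

We blow up $K$ in two stages.

1. For each cusp $c$, blow up the point over $c$ where two graphs meet. Then blow up the point where their strict transforms meet, and continue until they are separated. This takes $e_c$ steps, with centres $p_{c,1},\dots,p_{c,e_c}$, all on the strict transform of $\Sigma$. On that surface, let $\ell_{c,j}$ be the strict transform of the exceptional curve over $p_{c,j}$.

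2. Blow up, one after another in a fixed order, the strict transforms of $\sigma_1,\sigma_2,\sigma_3$ and of all the $\ell_{c,j}$ with $j<e_c$.

All centres are smooth, have codimension at least $2$, and avoid $o$. Let $X$ be the resulting variety, and let $X^\sharp$ be obtained in the same way from $K^\sharp$. Then $X$ is normal and projective, with one singular point. The projection $X^\sharp\to C$ defines a rational map $\varphi:X\dashrightarrow C$.

Let $E_i$ denote the total transforms of the successive exceptional divisors. Together with $H$, they generate $\operatorname{Pic}X$. Write $E_{c,j}$ for the one with centre $p_{c,j}$. After the first stage we have
$$\ell_{c,j}\cdot E_{c,j}=-1,\qquad \ell_{c,j}\cdot E_{c,j+1}=1\quad(j<e_c),\qquad \sigma_i\cdot E_{c,j}=1,\tag{3.1.3}$$
where the last equality holds for the two graphs which meet over $c$.

**3.2.** We first control all polarizations of $X$.

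**Proposition.** *If $r$ is large enough, then for every ample line bundle $L$ on $X$ the class $m(\varphi,L)/L^n$ is not pointed.*

*Proof.* Intersecting with a general ruling of the cone, we can write
$$L=u\Big(H-\sum_i\varepsilon_iE_i\Big),\qquad u>0,\quad\varepsilon_i\in\mathbb Q.$$
A general line in a general fibre of the $i$-th exceptional divisor misses the later centres, because $n\ge4$. Its degree with respect to $L$ is $u\varepsilon_i$. Hence $\varepsilon_i>0$.

Let $\Sigma^\sharp\subset X^\sharp$ be the closure of the strict transform of $\Sigma$. This projective surface does not depend on $r$, and neither do the restrictions of $H$ and of the $E_i$ to it. Each $E_i$ restricts to a nonzero effective divisor. Fix an ample divisor $G$ on $\Sigma^\sharp$. Since $L$ is nef on this surface,
$$\sum_i\varepsilon_i\le\sum_i\varepsilon_i\,(E_i\cdot G)\le H\cdot G.$$
So $\varepsilon=(\varepsilon_i)$ lies in a bounded set which is independent of $r$ and $L$.

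Now expand $L^n$ on $X^\sharp$ and push forward to $C$. The term $H^n$ is $c_1(M)^{n-1}\cap[V]$. It contributes $N_rA$, where
$$N_r=(n-1)\,r^{n-2}\,(B_0^{n-2}).$$
Every other monomial contains some $E_i$, so it can be computed in a neighbourhood of that divisor. Let $Y^\circ$ be a neighbourhood of $y$ on which $B_0$ is trivial. All centres lie over the open set $\operatorname{Tot}(A)\times Y^\circ$ of $K$, and on this set $H$ is the pull-back of $A$. The images of the other monomials in $\operatorname{Pic}(C)$ are therefore independent of $r$. Thus
$$m(\varphi,L)=u^n\big(N_rA+P(\varepsilon)\big),$$
where $P$ is a polynomial with coefficients in $\operatorname{Pic}(C)$ which does not depend on $r$.

Let $\Lambda\subset\operatorname{Pic}(C)\otimes\mathbb Q$ be spanned by $A$ and the coefficients of $P$. Since $N_r\to\infty$ and $\varepsilon$ is bounded, $m(\varphi,L)/L^n$ tends to $A/d$ in $\Lambda\otimes\mathbb R$ as $r\to\infty$, uniformly in $L$. By Theorem 1.3, $\Lambda$ contains only finitely many pointed classes. By the choice of $\beta$, the class $A/d$ is not one of them. ◇

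We fix $r$ satisfying (3.1.2) and this proposition. The corresponding variety $X$ is the one in Theorem 1.

**3.3.** The cone deforms only to cones.

**Lemma.** *Let $\mathcal K\to D$ be a deformation of $K$. There is a deformation $(\mathcal C,\mathcal A)$ of $(C,A)$ such that $\mathcal K$ is the relative cone over $(\mathcal C\times Y,\ \mathcal A\boxtimes B)$.*

*Proof.* We have $H^1(V,M)=0$ by 1.3, (3.1.2) and the Künneth formula. By Theorem 1.4 (i), $V$ extends to a divisor $\mathcal V\subset\mathcal K$ which is smooth over $D$. Let $\mathcal M$ be its normal bundle. After shrinking $D$, the fibres $K_t$ are normal and $\mathcal V$ is relatively ample.

By (3.1.1), $H^1(V,T_V)=H^1(C,T_C)$. So the Kuranishi family of $V$ is the product of that of $C$ with $Y$. Hence $\mathcal V\simeq\mathcal C\times Y$ for a deformation $\mathcal C$ of $C$. Since $H^1(Y,\mathcal O_Y)=0$, we have $\mathcal M\simeq\mathcal A\boxtimes B$.

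Let $\mathcal T$ be the relative tangent bundle of $\mathcal V$. By (3.1.2) and the Künneth formula, $\mathcal M^{-j}$ and $\mathcal T\otimes\mathcal M^{-j}$ have no $H^0$ and no $H^1$ on any fibre, for $j\ge1$. The same then holds on $\mathcal V$, because $D$ is Stein.

We compare the infinitesimal neighbourhoods of $\mathcal V$ in $\mathcal K$ and in $\operatorname{Tot}(\mathcal M)$, starting from the identity of $\mathcal V$ and of its normal bundle. An isomorphism over $D$ of the $(j-1)$-st neighbourhoods extends locally to the $j$-th ones. The local extensions form a torsor under a sheaf on $\mathcal V$. This sheaf is $\mathcal T\otimes\mathcal M^{-1}$ if $j=1$. For $j\ge2$ it has a two-step filtration with quotients $\mathcal T\otimes\mathcal M^{-j}$ and $\mathcal M^{1-j}$. So there is a unique global extension at each step, and the two formal neighbourhoods are isomorphic. By uniqueness, the isomorphism is the given one over $t=0$.

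Next, $H^1(K_t,\mathcal O(-jV_t))=0$ for large $j$ by the lemma of Enriques–Severi–Zariski. The exact sequence
$$H^1(K_t,\mathcal O(-(j+1)V_t))\to H^1(K_t,\mathcal O(-jV_t))\to H^1(V_t,M_t^{-j})=0$$
extends this vanishing to all $j\ge1$. These negative line bundles also have no sections. Therefore $\mathcal O(m\mathcal V)$ has the same sections on $\mathcal K$ as on the formal neighbourhood of $\mathcal V$.

Writing $f_*$ for direct images on $D$, we obtain an isomorphism of graded algebras
$$\bigoplus_{m\ge0}f_*\mathcal O(m\mathcal V)\simeq\Big(\bigoplus_{j\ge0}f_*\mathcal M^j\Big)[x].$$
Since $\mathcal V$ is relatively ample, this proves the lemma. ◇

**3.4.** The marked curves now freeze the class of 1.5.

**Proposition.** *Let $\mathcal X\to D$ be a deformation of $X$, and let $\mathcal L$ be a relatively ample line bundle. After shrinking $D$, there are rational maps $\varphi_t:X_t\dashrightarrow C$, with $\varphi_0=\varphi$, such that a fixed positive multiple of $m(\varphi_t,\mathcal L_t)\in\operatorname{Pic}(C)$ is independent of $t$.*

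*Proof.* Apply Theorem 1.4 (ii) to each blow-up in turn, starting with the last. It shows that $\mathcal X$ is obtained from a deformation $\mathcal K$ of $K$ by blowing up deformations $p^t_{c,j}$, $\sigma_i^t$, $\ell_{c,j}^t$ of the centres. By Lemma 3.3, $K_t$ is the cone over $(C_t\times Y,A_t\boxtimes B)$. For small $t$, the centres avoid the vertex.

The map $\sigma_i^t\to C_t$ is an isomorphism, since it is one for $t=0$. The pull-back of $B$ to $\sigma_i^t$ has degree zero, so $\sigma_i^t$ maps to a point $y_i(t)\in Y$. Thus the image of $\sigma_i^t$ in $K_t$ is the graph of a section over $C_t\times\{y_i(t)\}$.

The intersection numbers (3.1.3) are independent of $t$. Let $j<e_c$, and consider the image of $\ell_{c,j}^t$ just after $p^t_{c,j}$ has been blown up. By the first equality of (3.1.3), this image lies in the exceptional divisor. By the second, it passes through $p^t_{c,j+1}$. Hence $p^t_{c,j+1}$ lies on the exceptional divisor over $p^t_{c,j}$. In other words, the points $p^t_{c,1},\dots,p^t_{c,e_c}$ remain infinitely near.

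By the third equality, the two graphs associated with $c$ pass through all these points. In particular they meet, so they lie over the same point of $Y$. Each pair of graphs is associated with some cusp, so $y_1(t)=y_2(t)=y_3(t)$. Moreover, the difference of the two sections vanishes to order at least $e_c$ at a point $c_t\in C_t$ close to $c$.

Let $a_t,b_t\in H^0(C_t,A_t)$ be the differences which deform $a$ and $b$. The numbers $e_c$ along each fibre of $\beta$ add up to $d=\deg A_t$. So we have found all the zeros of $a_t$, $b_t$ and $a_t-b_t$, with their exact orders.

Thus $\beta_t=a_t/b_t$ has degree $d$, and it has the same ramification indices as $\beta$ over $0,1,\infty$. By the Riemann–Hurwitz formula, it is unramified elsewhere. A covering space of $(\mathbb P^1\setminus\{0,1,\infty\})\times D$ is a product with $D$. We may therefore identify $\mathcal C$ with $C\times D$ in such a way that $\beta_t=\beta$, $A_t\simeq A$ and $c_t=c$.

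The projection to $C$ is now a holomorphic map on the complement of the vertices in $\mathcal X$. It defines the maps $\varphi_t$.

We claim that $m(\varphi_t,\mathcal L_t)$ is an integral combination of cusps. Let $C^\circ$ be the complement of the cusps in $C$. As in 3.1, $\mathcal L_t$ is an integral combination of $H$ and the exceptional divisors.

The centres $p_{c,j}^t$ and $\ell_{c,j}^t$ lie over cusps. Over $C^\circ$, the only centres are therefore three disjoint sections. Each has normal bundle $A\oplus\mathcal O^{n-2}$, and $H$ restricts to $A$ on each of them. So every monomial of degree $n$ pushes forward to a multiple of $A$ in $\operatorname{Pic}(C^\circ)$. But $b$ trivializes $A$ on $C^\circ$. This proves the claim.

By Lemma 1.5, a fixed multiple of $m(\varphi_t,\mathcal L_t)$ is holomorphic in $t$. It takes its values in a countable set, so it is constant. ◇

## 4. Specialization.

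**4.1.** *Proof of Theorem 1.* Let $\mathcal X\to S$ be a flat projective family over an irreducible variety, with a relatively ample line bundle $\mathcal L$. Suppose that the fibre over $s_1$ is $X$, and that the fibre $Z$ over $s_0$ is reduced and irreducible.

Join $s_0$ to $s_1$ by an irreducible curve and normalize it. We may thus assume that $S$ is a smooth curve. Set
$$\mu=m(\varphi,\mathcal L_{s_1})\in\operatorname{Pic}(C)\otimes\mathbb Q.$$
By Proposition 3.2, $\mu/\deg\mu$ is not pointed.

Proposition 3.4 gives rational maps $\varphi_t:X_t\dashrightarrow C$ for $t$ in a disc around $s_1$. We first put them into an algebraic family.

The closures of their graphs are uncountably many points of the relative Hilbert scheme of $\mathcal X\times C$ over $S$. This scheme has countably many components. Choose an irreducible closed subset $T$ which contains uncountably many of these points and has minimal dimension with this property. These points are then dense in $T$, and $T$ dominates $S$.

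Being the graph of a rational map is a constructible condition. So, over a smooth dense open subset $T^\circ\subset T$, the universal subscheme is a family of graphs of rational maps $\Psi_\tau$. By Lemma 1.5, after shrinking $T^\circ$, a multiple of $m(\Psi_\tau,\mathcal L)$ is a morphism in $\tau$. By Proposition 3.4, a further multiple is constant on a dense subset. Hence $m(\Psi_\tau,\mathcal L)=\mu$ in $\operatorname{Pic}(C)\otimes\mathbb Q$ for all $\tau\in T^\circ$.

Choose a curve in $T^\circ$ which dominates $S$, and replace $S$ by its normalization in the function field of that curve. This is a finite surjective base change, so $Z$ is still a fibre, over a point which we again call $s_0$. We now have a rational map $\Psi:\mathcal X\dashrightarrow C$ such that
$$m(\Psi_s,\mathcal L_s)=\mu\quad\text{in }\operatorname{Pic}(C)\otimes\mathbb Q\tag{4.1.1}$$
for all but finitely many $s$.

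The total space $\mathcal X$ is integral, and $Z$ is a reduced and irreducible Cartier divisor in it. So the local ring of $\mathcal X$ at the generic point of $Z$ is a discrete valuation ring. Since $C$ is complete, $\Psi$ is defined at that point. It induces a rational map $\Psi_{s_0}:Z\dashrightarrow C$.

By Lemma 1.5, a multiple of $m(\Psi_s,\mathcal L_s)$ is a morphism near $s_0$. The torsion subgroup of $\operatorname{Pic}(C)$ is countable, so by (4.1.1) this morphism takes only countably many values. It is therefore constant, and (4.1.1) also holds at $s_0$.

If $\Psi_{s_0}$ were constant with value $p$, we would obtain $\mu=(\deg\mu)\,p$. This contradicts Proposition 3.2. Hence $\Psi_{s_0}$ is dominant.

Finally, a toric variety is rational, and a rational variety does not dominate a curve of positive genus. ◇

**4.2. Remark.** The vertex is essential to this argument. On $X^\sharp$, an ample line bundle can be twisted by $\varphi^*\eta$ with $\eta\in\operatorname{Pic}^0(C)$. This adds a positive multiple of $\eta$ to $m(\varphi,L)$, so the class can be moved to a multiple of any point. Such twists do not descend to $X$. On the bare cone $K$, the same effect is obtained by deforming $A$, and the marked curves are there to rule this out.

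On the other hand, by Theorem 3, blowing up finitely many further points of $X$ produces a variety which satisfies (a).

## BIBLIOGRAPHY

[1]. V. ALEXEEV and M. BRION. *Toric degenerations of spherical varieties*, Selecta Math., 10, (2004), 453–478.

[2]. D. ANDERSON. *Okounkov bodies and toric degenerations*, Math. Ann., 356, (2013), 1183–1202.

[3]. D. ANDERSON, A. KÜRONYA and V. LOZOVANU. *Okounkov bodies of finitely generated divisors*, Int. Math. Res. Not., (2014), No. 9, 2343–2355.

[4]. G. V. BELYI. *On Galois extensions of a maximal cyclotomic field*, Math. USSR Izv., 14, (1980), 247–256.

[5]. O. BENOIST. *Le théorème de Bertini en famille*, Bull. Soc. Math. France, 139, (2011), 555–569.

[6]. P. CALDERO. *Toric degenerations of Schubert varieties*, Transform. Groups, 7, (2002), 51–60.

[7]. G. FALTINGS. *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math., 73, (1983), 349–366.

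[8]. A. FUJIKI and S. NAKANO. *Supplement to "On the inverse of monoidal transformation"*, Publ. Res. Inst. Math. Sci., 7, (1971/72), 637–644.

[9]. T. FUJITA. *Impossibility criterion of being an ample divisor*, J. Math. Soc. Japan, 34, (1982), 355–363.

[10]. N. ILTEN and O. LAUTSCH. *Toric degenerations of low degree hypersurfaces*, arXiv:2208.11645.

[11]. N. ILTEN and M. WROBEL. *Khovanskii-finite valuations, rational curves, and torus orbits*, J. Comb. Algebra, 4, (2020), 141–166.

[12]. K. KAVEH, C. MANON and T. MURATA. *On degenerations of projective varieties to complexity-one T-varieties*, arXiv:1708.02698.

[13]. K. KODAIRA. *On stability of compact submanifolds of complex manifolds*, Amer. J. Math., 85, (1963), 79–94.

[14]. R. LAZARSFELD and M. MUSTAŢĂ. *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér., 42, (2009), 783–835.

[15]. M. McQUILLAN. *Division points on semi-abelian varieties*, Invent. Math., 120, (1995), 143–159.

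[16]. T. MURATA and L. BOSSINGER. *Maps to toric varieties, toric degenerations and integrable systems à la Harada–Kaveh*, arXiv:2210.13137.

[17]. M. SCHLESSINGER. *On rigid singularities*, Rice Univ. Studies, 59, (1973), 147–162.

[18]. R. VAKIL. *Murphy's law in algebraic geometry: badly-behaved deformation spaces*, Invent. Math., 164, (2006), 569–590.

Keywords: Toric Degeneration, Hilbert Scheme, Okounkov Body, Belyi Map.
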